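\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand\PP{\mathbb P}
\newcommand\QQ{\mathbb Q}
\newcommand\EE{\mathbb E}
\newcommand\RR{\mathbb R}
\newcommand\FF{\mathcal F}
\newcommand\Var{\operatorname{Var}}
\newcommand\Cov{\operatorname{Cov}}
\newcommand\Conf{\operatorname{Conf}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title[Rigidity of Log-Gases]{Rigidity of One-Dimensional Log-Gases in an Arbitrary External Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A point process is rigid when the particles outside a bounded set determine how many lie inside. We prove that every weak limit of one-dimensional log-gases, at any temperature and in arbitrary external fields, is rigid up to one particle: it is rigid, or it is a mixture of two rigid processes. Non-rigid limits exist. We rule them out under translation invariance, under perfect screening, and for smooth potentials when the particle count grows like a power. In particular, the hard edge process $\mathrm{Bessel}_\beta$ is rigid for every $\beta>0$. So is the determinantal process with the non-Hermitian Wright kernel. The main step is to interlace two copies of the gas and apply a discrete Pr\'ekopa--Leindler inequality.
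\end{abstract}
\maketitle

\section{Introduction.}

\subsection{Rigidity and Log-Gases.}
We write $\Conf(\RR)$ for the space of locally finite configurations on the line, with multiplicities allowed, endowed with the vague topology. The number of particles in a Borel set $B$ is denoted by $\#_B$, and $S_f(X)=\sum_{x\in X}f(x)$. For a point process $\PP$, we denote by $\FF_C^{\PP}$ the completed $\sigma$-algebra generated by the particles in $C$. Following Ghosh \cite{G} and Ghosh and Peres \cite{GP}, we call $\PP$ {\bf rigid} if $\#_B$ is $\FF^{\PP}_{\RR\setminus B}$-measurable for all bounded Borel sets $B$.

Bufetov \cite{Buf} proved rigidity for the determinantal processes with the Airy, the Bessel and the Gamma kernel by estimating these kernels. All three processes are limits of finite systems with logarithmic repulsion. Our aim is to find out how much rigidity follows from the repulsion alone.

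Let $X,X'$ be configurations of $N$ points each, and let $z_1\le\dots\le z_{2N}$ be the points of their union, listed with multiplicity. The {\it interlacing} of $X,X'$ is the pair
$$Y=\{z_1,z_3,\dots,z_{2N-1}\},\qquad Y'=\{z_2,z_4,\dots,z_{2N}\}.$$
A Borel function $D\ge0$ of $N$-point configurations is {\it admissible} if $D(X)D(X')\le D(Y)D(Y')$ for all $X,X'$.

{\bf Definition.} Let $\beta>0$. A {\bf log-gas} is a probability measure of the form
\begin{equation}\label{gas}
\mathrm{const}\cdot D(x_1,\dots,x_N)\prod_{i<j}|x_i-x_j|^{\beta}\prod_{i=1}^N\mu(dx_i),
\end{equation}
where $D$ is admissible and $\mu$ is any $\sigma$-finite measure on $\RR$. If $D\equiv1$, we call it a $\beta$-{\bf ensemble}. The class $\mathscr G_\beta$ consists of all point processes that are weak limits of log-gases, with $N$, $\mu$ and $D$ allowed to vary freely along the sequence.

The measure $\mu$ plays the role of the external field. It may be discrete or singular. Affine maps take log-gases to log-gases, so $\mathscr G_\beta$ contains every scaling limit.

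The factor $D$ brings in non-Hermitian determinantal processes. By Lemma \ref{energy} below, $\prod_{i<j}|\theta(x_i)-\theta(x_j)|$ is admissible for any increasing function $\theta$. The function $|\det(w_i(x_j))|$ is admissible whenever the determinant is positive for $x_1<\dots<x_N$: this is an instance of Skandera's inequalities for minors \cite{Sk}, see also \cite[Section 6]{FP}. Thus $\mathscr G_1$ contains all limits of polynomial ensembles built from Chebyshev systems.

\subsection{The Main Results.}

\begin{theorem}\label{main}
Let $\beta>0$ and $\PP\in\mathscr G_\beta$. There is a Borel set $E\subset\Conf(\RR)$ such that, for every bounded Borel set $B$, the random variable $\#_B-\chi_E$ is $\FF^{\PP}_{\RR\setminus B}$-measurable.

In particular, given the configuration outside $B$, the number $\#_B$ takes at most two values, which are consecutive. If $\PP$ is not rigid, it is a mixture of the two rigid processes $\PP(\,\cdot\,|E)$ and $\PP(\,\cdot\,|E^c)$.
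\end{theorem}

The exceptional particle cannot be dispensed with. For $N=1$ and $\mu=\delta_0+\delta_n$, the limit as $n\to\infty$ has one particle or none, with equal probabilities. The same happens for analytic potentials at the birth of a cut \cite{Cl}, where a new well holds either $k$ or $k+1$ eigenvalues. The remaining results exclude this alternative.

\begin{theorem}\label{crit}
A process $\PP\in\mathscr G_\beta$ is rigid under any one of the following conditions.
\begin{enumerate}
\item[(a)] $\PP$ is invariant under some nonzero translation.
\item[(b)] $\PP$ has correlation functions $\rho_1,\rho_2$ with respect to a measure $\lambda$, the function $\rho_1(x)\rho_1(y)-\rho_2(x,y)$ is integrable on $B\times\RR$ for every bounded $B$, and for almost every $x$
$$\int\bigl(\rho_1(x)\rho_1(y)-\rho_2(x,y)\bigr)\,\lambda(dy)=\rho_1(x).$$
\item[(c)] For some $\varphi\in C^1_c(1,2)$ we have
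$$\lim_{\eta\to0}\ \liminf_{R\to\infty}\ \sup_{c\in\RR}\ \PP\bigl(|S_{\varphi(\cdot/R)}-c|<\eta\bigr)=0.$$
\end{enumerate}
\end{theorem}

Condition (b) is the sum rule of perfect screening. For a determinantal process it reads $\int K(x,y)K(y,x)\lambda(dy)=K(x,x)$, which holds for every orthogonal projection. The Airy, the Bessel and the Gamma kernel are limits of orthogonal polynomial ensembles (for the last one see \cite{BO}), so the three results of \cite{Buf} follow. Condition (c) says that a gas is rigid as soon as it keeps fluctuating at large distances. We verify it for smooth potentials.

\begin{theorem}\label{smooth}
Let $\PP$ be the limit of $\beta$-ensembles with reference measures $\mu_n$. Assume that there are $\kappa,c_0,C_0>0$ and an integer $m\ge1$ such that:
\begin{enumerate}
\item for every large $R$ and all $n\ge n(R)$, the measure $\mu_n$ has a density $e^{-V_n}$ on $[R/2,3R]$, where $V_n\in C^{2m}$ and $|V_n^{(2m)}|\le C_0R^{\kappa-2m}$;
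\item $R^{-\kappa}\#_{[0,R]}\to c_0$ in $\PP$-probability as $R\to\infty$.
\end{enumerate}
Then $\PP$ is rigid.
\end{theorem}

Suppose that the weight is $e^{-NV}$, that $V$ is $C^\infty$ near a point $x_0$, and that a neighbourhood of $x_0$ is magnified by a factor of at least $N^{\delta}$. The derivative of order $2m$ of the rescaled potential is then $O(N^{1-2m\delta})$, so (1) holds for large $m$. The theorem thus applies in the bulk, at the edges and at critical points of any order, with any number of cuts. Condition (2) is the growth expected where the equilibrium density behaves like $|x-x_0|^{\kappa-1}$. It is known for the classical limits; at critical points it remains a hypothesis.

At a hard edge there is a criterion that allows any admissible $D$.

\begin{theorem}\label{hard}
Let $\PP_n$ be log-gases on $(0,\infty)$ with the same $\beta$, converging to a process $\PP$ with no particle at $0$. Assume that, for all small $\varepsilon>0$, the measures $\prod_i x_i^{\varepsilon}\cdot\PP_n$ are finite and converge, after normalization, to a process $\PP^{(\varepsilon)}$. If $\PP^{(\varepsilon)}\to\PP$ as $\varepsilon\to0$, then $\PP$ is rigid.
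\end{theorem}

{\bf Remark.} Earlier results on the line concern particular processes, or assume decay of correlations. Rigidity is due to Ghosh \cite{G} for the sine-process, to Bufetov, Nikitin and Qiu \cite{BNQ} for Pfaffian sine and Bessel processes, and to Berezin \cite{Be} for the non-Hermitian critical process of matrix products. For general $\beta$, it was proved for $\mathrm{Sine}_\beta$ by Chhaibi and Najnudel \cite{CN} and by Dereudre, Hardy, Lebl\'e and Ma\"{\i}da \cite{DHLM}, and for $\mathrm{Airy}_\beta$ by Gaudreau Lamarre, Ghosal, Li and Liao \cite{GGLL}. Ghosh and Lebowitz \cite{GL} derive rigidity of stationary processes from the sum rule together with quadratic decay of correlations. Ghosh and Krishnapur \cite{GK} show that a rigid determinantal process with a Hermitian kernel must be given by a projection. To our knowledge, rigidity was not known for $\mathrm{Bessel}_\beta$ with general $\beta$ (Corollary \ref{bessel}) or for the Wright kernel (Corollary \ref{wright}).

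\subsection{Additive Functionals.}
The scheme of \cite{G,GP,Buf} looks for functions $f$, equal to $1$ on a large set, such that $S_f$ has small variance. By the example above, such functions need not exist for $\PP\in\mathscr G_\beta$. We look instead for functions such that $S_f$ asymptotically varies in a range of length one.

On the set of compact intervals $I=[u,v]$, $u<v$, consider the measure
$$J(dI)=\beta\,\frac{du\,dv}{(v-u)^2}.$$
By a {\it profile} we mean a $J$-integrable function $t(I)$ that vanishes unless $I$ lies in some fixed bounded interval. Set
$$f_t(x)=\int_{I\ni x}t(I)\,J(dI),\qquad\text{so that}\qquad S_{f_t}=\int t(I)\,\#_I\,J(dI).$$
The function $f_t$ is continuous and compactly supported.

\begin{proposition}\label{key}
If $\PP\in\mathscr G_\beta$ and $t$ is a profile with $|t|\le1$, then
$$\EE e^{S_{f_t}}\cdot\EE e^{-S_{f_t}}\le\exp\int|t|\,dJ.$$
\end{proposition}

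Two features of this bound are used. The exponent is linear in $t$, and its coefficient is exactly $1$. Bounded variance would not suffice for Theorem \ref{main}.

\section{Interlacing and Exponential Moments.}

\subsection{Interlacing lowers the energy.}
Write $\Delta(X)=\prod_{i<j}|x_i-x_j|$ and
$$\mathcal E(X,X')=\int\Bigl\lfloor\tfrac14\bigl(\#_I(X)-\#_I(X')\bigr)^2\Bigr\rfloor J(dI).$$
The next lemma quantifies a principle familiar from Hubbard's work \cite{Hu}: a convex repulsion favours evenly spread particles.

\begin{lemma}\label{energy}
Let $X,X'$ be $N$-point configurations without multiple points, with interlacing $Y,Y'$. Then
$$\bigl(\Delta(Y)\Delta(Y')\bigr)^\beta=e^{\mathcal E(X,X')}\bigl(\Delta(X)\Delta(X')\bigr)^\beta.$$
\end{lemma}

\begin{proof}
Note that $Y$ and $Y'$ have no multiple points either. If $0<r=|x-y|<L$, then
\begin{equation}\label{pair}
J\{I:\ x,y\in I,\ |I|\le L\}=\beta\int_r^L\frac{s-r}{s^2}\,ds=\beta\Bigl(\log\frac Lr-1+\frac rL\Bigr).
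\end{equation}
Summing over pairs gives, as $L\to\infty$,
$$\int_{|I|\le L}\binom{\#_I(X)}2J(dI)=-\beta\log\Delta(X)+\beta\binom N2(\log L-1)+o(1),$$
and likewise for $X',Y,Y'$. An interval $I$ contains consecutive points $z_j$. Hence, if $a=\#_I(X)$ and $a'=\#_I(X')$, then $\#_I(Y)$ and $\#_I(Y')$ are $\lceil\frac{a+a'}2\rceil$ and $\lfloor\frac{a+a'}2\rfloor$ in some order. It remains to integrate the identity
$$\binom a2+\binom{a'}2-\binom{\lceil\frac{a+a'}2\rceil}2-\binom{\lfloor\frac{a+a'}2\rfloor}2=\Bigl\lfloor\frac{(a-a')^2}4\Bigr\rfloor$$
over $|I|\le L$ and let $L\to\infty$.
\end{proof}

\subsection{A four functions inequality.}
We use the discrete Pr\'ekopa--Leindler inequality of Klartag and Lehec \cite{KL}, in the form given by Halikias, Klartag and Slomka \cite[Theorem 1.2]{HKS}. If $a_1,\dots,a_4:\mathbb Z^M\to[0,\infty)$ satisfy
$$a_1(h)\,a_2(h')\le a_3\bigl(\lceil\tfrac{h+h'}2\rceil\bigr)\,a_4\bigl(\lfloor\tfrac{h+h'}2\rfloor\bigr)\qquad\text{for all }h,h'\in\mathbb Z^M,$$
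with coordinatewise rounding, then
\begin{equation}\label{PL}
\textstyle\sum a_1\cdot\sum a_2\le\sum a_3\cdot\sum a_4.
\end{equation}

\begin{lemma}\label{four}
Let $\PP$ be the log-gas \eqref{gas}, let $c\in\RR$, and let $f_1,\dots,f_4$ be Borel functions with $\EE e^{S_{f_i}}<\infty$. Assume that
$$S_{f_1}(X)+S_{f_2}(X')\le S_{f_3}(Y)+S_{f_4}(Y')+\mathcal E(X,X')+c$$
for all $N$-point subsets $X,X'$ of a set of full $\mu$-measure. Then
$$\EE e^{S_{f_1}}\,\EE e^{S_{f_2}}\le e^c\,\EE e^{S_{f_3}}\,\EE e^{S_{f_4}}.$$
\end{lemma}

\begin{proof}
A factor $\prod_i\varrho(x_i)$ does not affect admissibility, because interlacing preserves the union of the two configurations. We may therefore assume that $\mu$ is a probability measure. Put $w_i=D\Delta^\beta e^{S_{f_i}}$. By Lemma \ref{energy} and the assumption,
\begin{equation}\label{w}
w_1(X)w_2(X')\le e^c\,w_3(Y)w_4(Y').
\end{equation}
If $X$ or $X'$ has a multiple point, \eqref{w} holds because its left side vanishes.

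Take $M$ independent samples from $\mu$ and order them as $\zeta_1\le\dots\le\zeta_M$. An $N$-element set $A\subset\{1,\dots,M\}$ defines a configuration $X_A=\{\zeta_k\}_{k\in A}$ and a vector $h_A\in\mathbb Z^M$, where $h_A(k)=|A\cap\{1,\dots,k\}|$. Let $A_1,A_2$ be the interlacing of $A,A'$. Then $X_{A_1},X_{A_2}$ is the interlacing of $X_A,X_{A'}$, and
$$h_{A_1}=\bigl\lceil\tfrac12(h_A+h_{A'})\bigr\rceil,\qquad h_{A_2}=\bigl\lfloor\tfrac12(h_A+h_{A'})\bigr\rfloor.$$
Define $a_i(h_A)=w_i(X_A)$, and let $a_i$ vanish on all other vectors. By \eqref{w} and \eqref{PL},
$$\sum_Aw_1(X_A)\sum_Aw_2(X_A)\le e^c\sum_Aw_3(X_A)\sum_Aw_4(X_A).$$
By the law of large numbers for $U$-statistics \cite{Hoe}, the averages $\binom MN^{-1}\sum_Aw_i(X_A)$ converge almost surely to $\int w_i\,d\mu^{\otimes N}$ as $M\to\infty$. The lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{key}.}
We apply Lemma \ref{four} in the way Maurey \cite{Ma} applies the classical Pr\'ekopa--Leindler inequality. Every integer $k$ satisfies $|k|\le1+\lfloor k^2/4\rfloor$. Since $|t|\le1$, this gives
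$$S_{f_t}(X)-S_{f_t}(X')=\int t(I)\bigl(\#_I(X)-\#_I(X')\bigr)J(dI)\le\int|t|\,dJ+\mathcal E(X,X').$$
Lemma \ref{four} with $f_1=f_t$, $f_2=-f_t$ and $f_3=f_4=0$ proves the proposition for a log-gas. The functions $e^{\pm S_{f_t}}$ are positive and continuous on $\Conf(\RR)$, so their expectations are lower semicontinuous under weak convergence. The bound therefore holds on all of $\mathscr G_\beta$. \qed

\section{Rigidity in an Arbitrary Field.}

\subsection{Proof of Theorem \ref{main}.}\label{secZ}
For $k\ge1$, let $\mathcal T_k$ be the set of profiles $t$ such that
$$0\le t\le1/k,\qquad\int t\,dJ=1,\qquad t(I)=0\ \text{ unless }\ I\supset[-k,k].$$
These sets are convex and decrease with $k$. They are nonempty because, by \eqref{pair}, the intervals containing $[-k,k]$ have infinite $J$-measure. If $t\in\mathcal T_k$, then $0\le f_t\le1$, and $f_t=1$ on $[-k,k]$.

By Proposition \ref{key}, $S_{f_t}$ is integrable. Put $\xi_t=S_{f_t}-\EE S_{f_t}$. The same proposition, applied to $st$, gives
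\begin{equation}\label{range}
\EE e^{s\xi_t}\cdot\EE e^{-s\xi_t}\le e^{s}\qquad(t\in\mathcal T_k,\ 0\le s\le k).
\end{equation}
Both factors are at least $1$ by Jensen's inequality, so each is at most $e^s$. Hence the sets $\{\xi_t:t\in\mathcal T_k\}$ are bounded and convex in $L_2(\PP)$. Their closures are weakly compact and nested, and so have a common element $Z$. Choose $t_k\in\mathcal T_k$ with $\|\xi_{t_k}-Z\|_2\le2^{-k}$, and write $f_k=f_{t_k}$, $\xi_k=\xi_{t_k}$. Then $\xi_k\to Z$ almost surely and in $L_2$.

By Fatou's lemma, $\EE e^{sZ}\,\EE e^{-sZ}\le e^s$ for all $s>0$. Raising this to the power $1/s$ and letting $s\to\infty$, we find a constant $z_0$ such that
$$z_0\le Z\le z_0+1\qquad\text{almost surely.}$$

Now let $B$ be a bounded Borel set. For large $k$, the variable $\xi_k-\#_B=S_{f_k\chi_{\RR\setminus B}}-\EE S_{f_k}$ depends only on the particles outside $B$. Therefore
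\begin{equation}\label{out}
W_B=Z-\#_B\quad\text{is $\FF^{\PP}_{\RR\setminus B}$-measurable.}
\end{equation}
Set $E=\{Z=z_0+1\}$. Outside $E$, the integer $\#_B$ lies in $[z_0-W_B,\,z_0-W_B+1)$. On $E$, it equals $z_0-W_B+1$. In both cases
$$\#_B-\chi_E=\lceil z_0-W_B\rceil.$$
This proves the first claim, and the others follow from it at once. \qed

We record from \eqref{out} that $\PP$ is rigid whenever $Z$ is constant.

\subsection{Proof of Theorem \ref{crit}.}

{\it Condition} (a). Let $T$ be a nonzero translation preserving $\PP$. Apply Theorem \ref{main} to the translates of $B$ and translate back. We find that $\#_B-\chi_E\circ T^j$ is $\FF^{\PP}_{\RR\setminus B}$-measurable for every $j$. By the ergodic theorem, so is $\#_B-\Phi$, where
$$\Phi=\lim_{n\to\infty}\frac1n\sum_{j<n}\chi_E\circ T^j.$$
The bounded function $\Phi$ can be approximated in $L_2$ by functions of the particles in a bounded window. Since $\Phi$ is $T$-invariant, this window can be moved off $B$ without changing the error. Hence $\Phi$ is $\FF^{\PP}_{\RR\setminus B}$-measurable, and so is $\#_B$.

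{\it Condition} (b). For a continuous compactly supported function $\varphi$,
$$\Cov(S_\varphi,\xi_k)=\int\varphi f_k\rho_1\,d\lambda-\iint\varphi(x)f_k(y)\bigl(\rho_1(x)\rho_1(y)-\rho_2(x,y)\bigr)\lambda(dx)\lambda(dy).$$
We have $0\le f_k\le1$ and $f_k\to1$. By dominated convergence and the sum rule, the right side tends to $0$. Thus $Z$ is orthogonal to every $\xi_j$, whence $Z=0$.

{\it Condition} (c). Suppose that $\PP$ is not rigid. By Theorem \ref{main}, there is an interval $B=[-b,b]$ such that $\chi_E$ is not $\FF^{\PP}_{\RR\setminus B}$-measurable. Set
$$p=\PP(E\,|\,\FF^{\PP}_{\RR\setminus B}),\qquad q=\min(p,1-p),\qquad\delta=\EE q>0,\qquad\QQ=\delta^{-1}q\,\PP.$$
Consider profiles $t$ with $|t|\le1$ that vanish unless $I\supset B$. For such a profile, $f_t$ is constant on $B$, with value $m_t=\int t\,dJ$. By Theorem \ref{main}, the variable
$$F_t=S_{f_t}-m_t\chi_E$$
is $\FF^{\PP}_{\RR\setminus B}$-measurable. Restricting the two expectations to $E$ and to $E^c$ respectively, we obtain
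$$\EE e^{S_{f_t}}\ge e^{m_t}\,\delta\,\EE_{\QQ}e^{F_t},\qquad\EE e^{-S_{f_t}}\ge\delta\,\EE_{\QQ}e^{-F_t}.$$
If $t\ge0$, the factor $e^{m_t}$ cancels the right side of Proposition \ref{key}. Using $\cosh x\ge1+x^2/2$ for the difference of two independent copies of $F_t$, we get
$$\Var_{\QQ}F_t\le\EE_{\QQ}e^{F_t}\cdot\EE_{\QQ}e^{-F_t}\le\delta^{-2}.$$
Since $F_t$ is linear in $t$, splitting $t$ into its positive and negative parts gives
\begin{equation}\label{frozen}
\Var_{\QQ}F_t\le4\delta^{-2}
\end{equation}
for all the profiles under consideration.

We may multiply $\varphi$ by a constant so that $|\varphi'|\le\beta/16$. For $R>b$ put
$$t^R([u,v])=-\frac{(v-u)^2}{\beta R^2}\,\varphi'(v/R)\,\chi_{[-2R,-R]}(u).$$
Then $|t^R|\le1$, $m_{t^R}=0$ and $f_{t^R}=\varphi(\cdot/R)$. If $R_{j+1}\ge2R_j$ for all $j$, the profiles $t^{R_j}$ have disjoint supports. Apply \eqref{frozen} to the finite sums $\sum_j\pm t^{R_j}$ and average over the signs. This yields
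$$\sum_j\Var_{\QQ}S_{\varphi(\cdot/R_j)}\le4\delta^{-2}.$$
As the sequence $R_j$ is arbitrary, $\Var_{\QQ}S_{\varphi(\cdot/R)}\to0$ as $R\to\infty$. Since $\PP\ge\delta\,\QQ$, Chebyshev's inequality shows that the lower limit in (c) is at least $\delta$ for every $\eta>0$. This contradicts (c). \qed

\subsection{Other pair potentials.}
The argument also identifies the convex repulsions for which Theorem \ref{main} is true.

\begin{proposition}\label{conv}
Let $g\in C^2(0,\infty)$ be convex, with $g'(r)\to0$ as $r\to\infty$, and put $g(0)=g(0+)$. Replace $|x_i-x_j|^\beta$ in \eqref{gas} by $e^{-g(|x_i-x_j|)}$. The conclusion of Theorem \ref{main} holds for all weak limits of these gases if and only if $g(r)\to-\infty$ as $r\to\infty$.
\end{proposition}

\begin{proof}
Take $J(dI)=g''(v-u)\,du\,dv$. Formula \eqref{pair} becomes
$$\int_r^L(s-r)g''(s)\,ds=g(r)-g(L)+(L-r)g'(L).$$
This is $g(r)$ plus a term independent of $r$, up to $o(1)$ as $L\to\infty$. Section 2 therefore applies unchanged, with multiple points allowed if $g(0)<\infty$. The intervals containing $[-k,k]$ have measure $\int_{2k}^\infty(-g')=g(2k)-g(\infty)$. If this is infinite, Section \ref{secZ} applies as well.

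If $g$ is bounded below, take $N=2$, $D\equiv1$ and $\mu=\delta_0+\delta_1+\delta_n+\delta_{2n}$. The limit as $n\to\infty$ has no particles outside $[0,1]$, and it has $0$, $1$ or $2$ particles inside, each with positive probability.
\end{proof}

This agrees with the non-rigid Riesz gases, $g(r)=\beta r^{-s}$ with $0<s<1$, found by Dereudre and Vasseur \cite{DV}.

\section{Smooth Potentials.}

\subsection{Proof of Theorem \ref{smooth}.}
We verify condition (c) of Theorem \ref{crit}. The method is integration by parts along a vector field, as in Johansson's loop equations \cite{Jo}. The distant particles create a field about which we know nothing in advance, and we bound it by a balance of forces.

Fix a nonzero $\varphi\in C_c^\infty(1,2)$. Fix also nonzero nonnegative smooth functions $\psi_1,\dots,\psi_{2m}$, supported in pairwise disjoint closed subintervals of $(1,2)$. Take $R$ large, divide all coordinates by $R$, and set $\nu=R^\kappa\ge1$ and $\Lambda=[1/2,3]$. Below, the constants $c_1$ and $C$ do not depend on $R$ or $n$.

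By assumption (2), for suitable $c_1,C>0$, the event
$$\mathcal G=\bigl\{\#_\Lambda<C\nu,\quad S_{(\varphi')^2}>c_1\nu,\quad S_{\psi_l}>c_1\nu\ \text{ for all }l\bigr\}$$
satisfies $\PP(\mathcal G)\to1$ as $R\to\infty$. This event is open in $\Conf(\RR)$.

Let $\PP_n$ be the $n$-th ensemble, with $n\ge n(R)$. Condition on the particles $y$ outside $\Lambda$, and write $\EE'$ for the conditional expectation. The remaining particles $x_1,\dots,x_k\in\Lambda$ have density proportional to $\Delta(x)^\beta\prod_ie^{-W(x_i)}$, where
$$W(x)=V_n(Rx)-\beta\sum_y\log|x-y|.$$
Call the outside configuration {\it good} if $\mathcal G$ has conditional probability at least $1/2$. In that case $k\le C\nu$. Put $\Gamma=\max_{[1,2]}|W''|$.

{\it The First Step: integration by parts.} For $\psi\in C_c^\infty(1,2)$, let $\partial_\psi=\sum_i\psi(x_i)\,\partial/\partial x_i$ and
$$A_\psi=\sum_i(W'\psi-\psi')(x_i)-\beta\sum_{i<j}\frac{\psi(x_i)-\psi(x_j)}{x_i-x_j}.$$
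Changing variables along the flow of $\psi$ and differentiating at time zero, we obtain
\begin{equation}\label{ibp}
\EE'\partial_\psi G=\EE'GA_\psi\qquad\text{for all }G\in C^1(\Lambda^k).
\end{equation}
A direct computation gives
$$\partial_\psi A_\psi=A_{\psi\psi'}+\sum_i\bigl(W''\psi^2+(\psi')^2\bigr)(x_i)+\beta\sum_{i<j}\Bigl(\frac{\psi(x_i)-\psi(x_j)}{x_i-x_j}\Bigr)^2.$$
By \eqref{ibp} with $G=1$, we have $\EE'A_{\psi\psi'}=0$. Taking $G=A_\psi$, we conclude that for a good outside configuration and for $\psi\in\{\varphi',\psi_1,\dots,\psi_{2m}\}$,
\begin{equation}\label{fisher}
\EE'A_\psi^2\le C(\nu\Gamma+\nu^2).
\end{equation}

{\it The Second Step: $\Gamma\le C\nu$ for a good outside configuration.} By \eqref{fisher} and Chebyshev's inequality, some configuration in $\mathcal G$ satisfies $|A_{\psi_l}|\le C(\sqrt{\nu\Gamma}+\nu)$ for all $l$. The terms of $A_{\psi_l}$ that do not involve $W'$ sum to $O(\nu^2)$. Hence
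$$\Bigl|\sum_iW'(x_i)\psi_l(x_i)\Bigr|\le C(\sqrt{\nu\Gamma}+\nu^2),\qquad\text{while}\qquad\sum_i\psi_l(x_i)>c_1\nu.$$
So each of our $2m$ disjoint intervals contains a point at which $|W'|\le C\Theta$, where $\Theta=\nu+\sqrt\Gamma$. Taking divided differences of $W'$ at these points, we find for each $j=1,\dots,2m$ a point of $[1,2]$ at which $|W^{(j)}|\le C\Theta$.

By assumption (1),
$$W^{(2m)}(x)=\beta(2m-1)!\sum_y(x-y)^{-2m}+O(\nu).$$
Every $y$ is at distance at least $1/2$ from $[1,2]$. The terms of the sum are therefore positive and vary on $[1,2]$ by a factor of at most $9^m$. Thus the bound on $W^{(2m)}$ at one point implies $|W^{(2m)}|\le C\Theta$ on all of $[1,2]$. By integration, the same follows successively for the lower derivatives. In particular $\Gamma\le C(\nu+\sqrt\Gamma)$, and so $\Gamma\le C\nu$.

{\it The Third Step: the statistic $S_\varphi$ is spread out.} Let $c\in\RR$ and $\eta>0$. Choose a nondecreasing $C^1$ function $h$ with $|h|\le2\eta$ and $h'\ge1$ on $[-\eta,\eta]$. Apply \eqref{ibp} with $\psi=\varphi'$ and $G=h(S_\varphi-c)$. Here $\partial_\psi G=h'(S_\varphi-c)\,S_{(\varphi')^2}\ge0$. For a good outside configuration, \eqref{fisher} and the second step give
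$$c_1\nu\,\EE'\chi_{\mathcal G\cap\{|S_\varphi-c|<\eta\}}\le2\eta\,\EE'|A_{\varphi'}|\le C\eta\nu.$$
The outside configuration fails to be good with probability at most $2\PP_n(\mathcal G^c)$. Hence
$$\PP_n(|S_\varphi-c|<\eta)\le C\eta+3\PP_n(\mathcal G^c).$$
The event on the left is open and $\mathcal G^c$ is closed, so the same inequality holds for $\PP$. Letting $R\to\infty$ and then $\eta\to0$, we obtain (c). \qed

\subsection{Examples: the soft and the hard edge for general $\beta$.}
Take $\beta>0$ and $a>-1$. The process $\mathrm{Bessel}_{\beta,a}$ of Ram\'{\i}rez and Rider \cite{RR} is the limit of the $n$-particle $\beta$-ensembles with weights $x^{\beta(a+1)/2-1}e^{-\beta x/(2n)}$ on $(0,\infty)$. The process $\mathrm{Airy}_\beta$ of Ram\'{\i}rez, Rider and Vir\'ag \cite{RRV} is the limit of the Gaussian $\beta$-ensembles at the edge of the spectrum; we take the left edge.

\begin{corollary}\label{bessel}
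The processes $\mathrm{Bessel}_{\beta,a}$ and $\mathrm{Airy}_\beta$ are rigid for all $\beta>0$ and $a>-1$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{smooth} with $m=1$. At the hard edge, $|V_n''(x)|\le Cx^{-2}$. Condition (2) holds with $\kappa=1/2$ by Holcomb's central limit theorem for the counting function \cite[Theorem 2]{Hol}. At the soft edge, $V_n''$ is a constant tending to $0$. Condition (2) holds with $\kappa=3/2$, because the $k$-th particle is almost surely asymptotic to $(3\pi k/2)^{2/3}$, see \cite{Vi}.
\end{proof}

\section{Hard Edges with an Admissible Factor.}

\subsection{Proof of Theorem \ref{hard}.}
We show that the variable $Z$ of Section \ref{secZ} is constant. For an $N$-point configuration on $(0,\infty)$ and a bounded Borel function $\tau$, put $H(v)=\#_{[0,v]}$ and
$$L_\tau=\int_0^\infty\tau(v)\bigl(H(v)-N\chi_{[1,\infty)}(v)\bigr)\frac{dv}v.$$
This is the additive functional of the function $x\mapsto\int_x^1\tau(v)\,dv/v$. In particular, $e^{L_{-\varepsilon}}=\prod_ix_i^\varepsilon$.

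We claim that if $|\tau_1-\tau_2|\le\beta$ and the four expectations are finite, then
\begin{equation}\label{super}
\EE_ne^{L_{\tau_1}}\,\EE_ne^{L_{\tau_2}}\le\EE_ne^{L_{\max(\tau_1,\tau_2)}}\,\EE_ne^{L_{\min(\tau_1,\tau_2)}}.
\end{equation}
Indeed, let $a(v)$ and $a'(v)$ be the values of $H(v)$ for $X$ and $X'$. Its values for $Y$ and $Y'$ are $\lceil\frac{a+a'}2\rceil$ and $\lfloor\frac{a+a'}2\rfloor$, in this order. Since
$$\max(a,a')-\Bigl\lceil\frac{a+a'}2\Bigr\rceil=\Bigl\lfloor\frac{|a-a'|}2\Bigr\rfloor\le\Bigl\lfloor\frac{(a-a')^2}4\Bigr\rfloor,$$
we have
$$\tau_1a+\tau_2a'\le\max(\tau_1,\tau_2)\Bigl\lceil\frac{a+a'}2\Bigr\rceil+\min(\tau_1,\tau_2)\Bigl\lfloor\frac{a+a'}2\Bigr\rfloor+\beta\Bigl\lfloor\frac{(a-a')^2}4\Bigr\rfloor.$$
Now $\int_{-\infty}^0\beta(v-u)^{-2}du=\beta/v$. The integral of the last term against $dv/v$ is therefore the contribution to $\mathcal E(X,X')$ of the intervals with $u<0<v$. Lemma \ref{four} gives \eqref{super}.

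The same computation shows that, for configurations on $(0,\infty)$,
$$S_{f_k}=\int\sigma_k(v)H(v)\,\frac{dv}v,$$
where $0\le\sigma_k\le\beta/k$ and $\sigma_k$ has compact support in $[k,\infty)$. Fix $j$, and choose $b$ so that $\sigma_j$ is supported in $(0,b)$. For large $k>b$, put $\varepsilon=\beta/k$ and
$$\tau_1=-\varepsilon,\qquad\tau_2=-\varepsilon\chi_{(0,b)}-\sigma_j-\sigma_k.$$
Then $|\tau_1-\tau_2|\le\beta$, and
$$\max(\tau_1,\tau_2)=-\varepsilon\chi_{(0,b)}-\sigma_k,\qquad\min(\tau_1,\tau_2)=-\varepsilon-\sigma_j.$$
Set $\Pi_\varepsilon=\prod_i\min(|x_i|/b,1)^\varepsilon$, and let $\EE_n^{(\varepsilon)}$ be the expectation under the normalized measure $\prod_ix_i^\varepsilon\cdot\PP_n$. Inequality \eqref{super} becomes
$$\EE_n\bigl[\Pi_\varepsilon e^{-S_{f_j}-S_{f_k}}\bigr]\le\EE_n\bigl[\Pi_\varepsilon e^{-S_{f_k}}\bigr]\cdot\EE_n^{(\varepsilon)}e^{-S_{f_j}}.$$
All the integrands are bounded and continuous. Letting $n\to\infty$ and multiplying both sides by a constant, we get
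$$\EE\bigl[\Pi_\varepsilon e^{-\xi_j-\xi_k}\bigr]\le\EE\bigl[\Pi_\varepsilon e^{-\xi_k}\bigr]\cdot\EE^{(\varepsilon)}e^{-\xi_j}.$$

Now let $k\to\infty$, so that $\varepsilon\to0$. Since there is no particle at $0$, we have $\Pi_\varepsilon\to1$ boundedly and almost surely. By \eqref{range}, the variables $e^{-\xi_k}$, $k\ge4$, are bounded in $L_4$, so they converge to $e^{-Z}$ in $L_2$. Finally, $\EE^{(\varepsilon)}e^{-\xi_j}\to\EE e^{-\xi_j}$ by assumption. Hence
$$\EE e^{-\xi_j-Z}\le\EE e^{-Z}\,\EE e^{-\xi_j}.$$
Letting $j\to\infty$ gives $\Var e^{-Z}\le0$. Thus $Z$ is constant, and $\PP$ is rigid. \qed

\subsection{Example: the determinantal process with the Wright kernel.}
Take $\alpha>-1$ and $\theta>0$. The Muttalib--Borodin ensemble
$$\mathrm{const}\cdot\prod_{i<j}(x_j-x_i)(x_j^\theta-x_i^\theta)\prod_ix_i^\alpha e^{-x_i}\,dx_i,\qquad x_i>0,$$
is a log-gas with $\beta=1$. Borodin \cite{Bo} showed that, after multiplication of the coordinates by $N^{1/\theta}$, it converges to the determinantal process on $(0,\infty)$ with reference measure $x^\alpha dx$ and kernel
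$$K^{\alpha,\theta}(x,y)=\theta\int_0^1J_{\frac{\alpha+1}\theta,\frac1\theta}(xs)\,J_{\alpha+1,\theta}\bigl((ys)^\theta\bigr)s^\alpha\,ds.$$
Here $J_{a,b}(x)=\sum_{l\ge0}(-x)^l/(l!\,\Gamma(a+bl))$ is Wright's generalized Bessel function. For $\theta=1$, this is the Bessel process up to scaling.

\begin{corollary}\label{wright}
The determinantal process with kernel $K^{\alpha,\theta}$ is rigid for all $\alpha>-1$ and $\theta>0$.
\end{corollary}

\begin{proof}
Reweighting by $\prod_ix_i^\varepsilon$ replaces $\alpha$ by $\alpha+\varepsilon$ and leaves the scaling unchanged. The kernel is jointly continuous in $\alpha>-1$ and $x,y\ge0$. By Hadamard's inequality, the Fredholm series for the Laplace functional is then continuous in $\alpha$, and hence so is the process. Theorem \ref{hard} applies.
\end{proof}

\end{document}
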